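\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\renewcommand{\epsilon}{\varepsilon}
\providecommand{\abs}[1]{\left\lvert#1\right\rvert}
\providecommand{\norm}[1]{\left\lVert#1\right\rVert}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Poisson Statistics for the Feinberg-Zee Random Hopping Matrix\\ and Other Random Tridiagonal Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the eigenvalues of large finite and periodic versions of the Feinberg-Zee Random Hopping Matrix on the scale of their spacing. We prove that they converge to a Poisson process near almost every point with respect to the density of states. The result holds for general non-degenerate tridiagonal matrices with bounded i.i.d.\ complex entries. It requires neither self-adjointness nor any regularity of the entries or of the density of states. In particular, it gives Poisson statistics and the exponential gap law for the Anderson-Bernoulli model at every non-zero coupling. The main step is a separation estimate for the eigenvalues. As a further consequence, the non-zero eigenvalues of a random tridiagonal sign matrix are simple with probability exponentially close to one.
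\end{abstract}

\section{Introduction}

The Feinberg-Zee Random Hopping Matrix \cite{FeZee} is the operator on $\ell^2(\Z)$ with zeros on the diagonal, ones on the superdiagonal and independent random signs on the subdiagonal. Its almost sure spectrum $\Sigma$ has mostly been approached through two families of finite matrices: the finite sections and the symbols of periodic operators. The eigenvalues of both lie in $\Sigma$ \cite{ChaChoLi2}, and both families fill out the same closed set \cite{Ha2}. This set contains the unit disk \cite{ChaDa}, and Hagger \cite{Ha} found infinitely many polynomials whose inverses map it into itself (see also \cite{ChaHa}).

These results concern the union of the spectra over all sign sequences. The computations in \cite{FeZee}, \cite{HoOrZee} and \cite{AmHaNe} show the eigenvalues of randomly drawn matrices, which form clouds with intricate, apparently self-similar patterns. One may ask whether nearby eigenvalues of such a matrix are correlated, or whether the patterns only reflect an irregular mean density. We show that the latter is the case, and we do so for general random tridiagonal matrices
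\[A_n := \begin{pmatrix} v_1 & b_2 & & \\ a_2 & v_2 & \ddots & \\ & \ddots & \ddots & b_n \\ & & a_n & v_n \end{pmatrix} \in \C^{n \times n}.\]
Throughout the paper we assume the following.
\begin{itemize}
\item $(v_j)_{j \in \Z}$ and $((a_j,b_j))_{j \in \Z}$ are bounded i.i.d.\ sequences in $\C$ and $\C^2$, independent of each other.
\item The products $w_j := a_jb_j$ are bounded away from zero.
\item At least one of $v_1$ and $w_1$ is not almost surely constant.
\end{itemize}
Adding $a_1e^{i\varphi}$ in the upper right corner and $b_1e^{-i\varphi}$ in the lower left corner gives the symbol $A_n(\varphi)$ of the corresponding $n$-periodic operator. The Feinberg-Zee model is the case $v_j = 0$, $b_j = 1$, $a_j = \pm 1$. The Anderson model is the case $a_j = b_j = 1$, and the Hatano-Nelson model is the case $a_j = 1/b_j = e^{g}$.

Let $\lambda_1, \ldots, \lambda_n$ be the eigenvalues of $A_n$. Goldsheid and Khoruzhenko \cite{GoKh} proved that $\frac{1}{n}\sum_j \delta_{\lambda_j}$ converges to a non-random probability measure $\nu$, the density of states. Write $B(z,r)$ for the open disk with centre $z$ and radius $r$. Our main result, Theorem \ref{poisson}, says that in small disks around $\nu$-almost every point the eigenvalues behave like a Poisson process with intensity $n\nu$. Since $\nu$ may be singular, distances are best measured with $\nu$ itself, and the limit is then universal: for $\nu$-almost every $z$,
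\begin{equation} \label{radial}
\sum_{j=1}^n \delta_{n\nu(B(z,\abs{\lambda_j - z}))} \ \Longrightarrow\ \text{the Poisson process of intensity one on } [0,\infty).
\end{equation}
At almost every point of the absolutely continuous part of $\nu$, the points $\sqrt{n}(\lambda_j - z)$ converge to a homogeneous planar Poisson process. If $A_n$ is self-adjoint and $\Nc(t) := \nu((-\infty,t])$, then for $\nu$-almost every $z$,
\begin{equation} \label{line}
\sum_{j=1}^n \delta_{n(\Nc(\lambda_j) - \Nc(z))} \ \Longrightarrow\ \text{the Poisson process of intensity one on } \R.
\end{equation}
The same statements hold for $A_n(\varphi)$ wherever the Lyapunov exponent exceeds
\[g := \tfrac{1}{2}\bigl|\E\log\abs{a_1/b_1}\bigr|.\]
This is no restriction for the Feinberg-Zee and Anderson models, where $g = 0$.

For self-adjoint operators with regular randomness, Poisson statistics go back to Molchanov \cite{Mo} and Minami \cite{Mi}. The form \eqref{line} was studied by Germinet and Klopp \cite{GeKl}, and Klopp \cite{Kl} derived the necessary two-eigenvalue estimates in one dimension from Wegner estimates. The closest earlier result on discrete randomness is due to Bourgain \cite{Bo}. He treated the Anderson-Bernoulli model at certain small algebraic couplings, for which the density of states is smooth. Related Bernoulli polymer models are considered in \cite{HiNa}. To our knowledge, these arguments all use self-adjointness together with quantitative information on $\nu$. At large coupling the density of states of the Anderson-Bernoulli model is not even absolutely continuous \cite{CaKlMa}, and we know of no earlier proof of \eqref{line} in this regime. Nor do we know of an earlier Poisson limit for the Feinberg-Zee matrix. The regular spacing proved in \cite{GoKh2} concerns the complex eigenvalues of the Hatano-Nelson model, which lie where the Lyapunov exponent equals $g$.

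As in \cite{Mo} and \cite{Mi}, we cut the matrix into independent blocks. The difficulty is to show that one block rarely has two eigenvalues in the same small disk. Spectral averaging is not available for discrete entries, and a non-normal tridiagonal matrix can have multiple eigenvalues. We therefore prove a global separation estimate (Theorem \ref{separation}). After a cut at a suitable site, the eigenvalue equation equates a rapidly varying rational function with an independent, nearly constant one. Two roots can then be close only if the second function lands near a critical value of the first. A differentiation argument turns this global estimate into a local one, relative to $\nu$, at almost every point. The idea of working with zeros of determinants instead of eigenvectors is taken from Goldstein and Schlag \cite{GoSch}, who separate the eigenvalues of quasi-periodic operators by varying a continuous parameter.

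Apart from classical complex analysis and probability, we only need the following theorem of Furstenberg.

\begin{prop} \label{furstenberg}
(\cite{Fu}, see also \cite[Chapter 4]{BeQu})
Let $h_1, h_2, \ldots$ be bounded i.i.d.\ matrices in $SL_2(\C)$. Suppose that the group generated by the support of their law is unbounded and leaves no finite non-empty subset of the Riemann sphere invariant. Then there is $\gamma > 0$ such that $\frac{1}{m}\E\log\norm{h_m \cdots h_1u} \to \gamma$ uniformly in unit vectors $u \in \C^2$.
\end{prop}

Section 2 begins with estimates for transfer matrices and determinants. The two theorems follow, and the limit laws are derived from them at the end.

\section{Eigenvalue statistics}

Let $A_{[p,q]}$ be the tridiagonal matrix on the sites $p, \ldots, q$. Put $P_{[p,q]}(\lambda) := \det(\lambda - A_{[p,q]})$, with $P_{[p,p-1]} := 1$, and let $N_{[p,q]}$ be the counting measure of its zeros with multiplicity. We abbreviate $P_n := P_{[1,n]}$ and $N_n := N_{[1,n]}$, and we write $N(f)$ for $\int f \, dN$. For $f \in C_c^2(\C)$ we have
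\begin{equation} \label{green}
N_{[p,q]}(f) = \frac{1}{2\pi}\int \Delta f \, \log\abs{P_{[p,q]}} \, dA,
\end{equation}
where $dA$ is area measure. All eigenvalues lie in a fixed disk. Hence, on any fixed bounded set, the $L^2$-norm of $\log\abs{P_{[p,q]}}$ is at most a constant times the degree.

The transfer matrices are
\[G_j := w_j^{-1/2}\begin{pmatrix} \lambda - v_j & -w_j \\ 1 & 0 \end{pmatrix} \in SL_2(\C),\]
with any fixed choice of square root, and $\gamma(\lambda)$ denotes their Lyapunov exponent. They act on the Riemann sphere by $G_j(\xi) = \lambda - v_j - w_j/\xi$. Expanding the determinants gives
\begin{align*}
x_{[p,q]} &:= P_{[p,q]}/P_{[p,q-1]} = G_q \cdots G_p(\infty),\\
y_{[p,q]} &:= w_pP_{[p+1,q]}/P_{[p,q]} = G_p^{-1} \cdots G_q^{-1}(0).
\end{align*}
In each quotient the numerator and denominator have no common zero. For $p \leq j < q$ we also get
\begin{equation} \label{glue}
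P_{[p,q]} = P_{[p,j]}P_{[j+1,q]}\left(1 - \frac{y_{[j+1,q]}}{x_{[p,j]}}\right),
\end{equation}
where $x_{[p,j]}$ and $y_{[j+1,q]}$ are independent. We use the chordal metric
\[d(\xi,\xi') := \frac{\abs{\xi - \xi'}}{(1+\abs{\xi}^2)^{1/2}(1+\abs{\xi'}^2)^{1/2}}.\]
The points $\xi,\xi'$ can be represented by unit vectors $u,u' \in \C^2$ with $\norm{u - u'} \leq 2d(\xi,\xi')$, and
\begin{equation} \label{chordal}
d(M\xi,M\xi') = \frac{d(\xi,\xi')}{\norm{Mu}\norm{Mu'}} \quad (M \in SL_2(\C)).
\end{equation}

Let $\Ec := \{v_1\}$ if $v_1$ is almost surely constant, and $\Ec := \emptyset$ otherwise. From now on $K$ is a compact subset of $\C \setminus \Ec$. The positive constants $C$, $c$ and $\alpha \leq 1$ depend on $K$ and on the law of the entries, and they may change from line to line.

The estimates in the first lemma are essentially those of Le Page and Guivarc'h (cf.\ \cite{BoLa}). We include a proof because we need them uniformly in $\lambda$.

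\begin{lem} \label{products}
Let $h_1, h_2, \ldots$ be independent copies of $G_1$, or independent copies of $G_1^{-1}$, and put $H_m = H_m^\lambda := h_m \cdots h_1$. For all $\lambda \in K$, $m \geq 1$, $0 < \epsilon < 1$, unit vectors $u$ and points $\xi,\xi'$ of the sphere:
\begin{itemize}
\item[(i)] $\PP(\norm{H_mu} \leq e^{cm}) \leq Ce^{-cm}$,
\item[(ii)] $\PP(d(H_m\xi,H_m\xi') \geq e^{-cm}) \leq Ce^{-cm}$,
\item[(iii)] $\PP(d(H_m\xi,\xi') \leq \epsilon) \leq C(\epsilon^\alpha + e^{-cm})$,
\item[(iv)] $\PP\bigl(\sup_{\lambda' \in B(\lambda,\epsilon)} d(H_m^{\lambda'}\xi,H_m^\lambda\xi) > \epsilon^{1/2}\bigr) \leq Cm\epsilon^\alpha$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\lambda \notin \Ec$. We first show that the group generated by the possible values of $G_1$ contains a non-trivial translation. If $G,G'$ have the same $w$ and different $v$, then $G'G^{-1}$ is one. If $v$ is constant, take $G,G'$ with $w \neq w'$. Then $G^{-1}G'$ and $G'G^{-1}$ are non-trivial affine maps with the distinct fixed points $0$ and $\lambda - v$, so their commutator is one. Thus the group is unbounded, and a finite invariant set is contained in $\{\infty\}$. As $G_1(\infty) \neq \infty$, Proposition \ref{furstenberg} applies. In particular $\gamma(\lambda) > 0$.

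(i) Given $\lambda_0 \in K$, choose $k$ with $\E\log\norm{H_ku} \geq 2$ at $\lambda_0$ for all unit vectors $u$. The same expectation is at least $1$ for $\lambda$ near $\lambda_0$. Since $\log\norm{H_ku}$ is bounded, there is $s > 0$ with $\E\norm{H_ku}^{-s} \leq 1 - s/2$ for these $\lambda$ and all $u$. By independence, $\E\norm{H_mu}^{-s} \leq Ce^{-cm}$. Markov's inequality and the compactness of $K$ give (i). Part (ii) follows from (i) and \eqref{chordal}.

For the remaining parts we may assume that $\epsilon$ is small and, in (iii), that $m$ is large. Choose $\Lambda \geq 2$ such that $\norm{h_j^{\pm 1}} \leq \Lambda$ and $d(h_j^\lambda\xi,h_j^{\lambda'}\xi) \leq \Lambda^2\abs{\lambda - \lambda'}$ for all $\xi$ and all $\lambda,\lambda'$ within distance one of $K$. Each $h_j$ is $\Lambda^2$-Lipschitz on the sphere.

(iii) Let $k \leq m$ be maximal with $\Lambda^k\epsilon \leq 1/2$, and let $M$ be the product of the last $k$ factors of $H_m$. Let $u$ and $u'$ be unit vectors representing $H_{m-k}\xi$ and $\xi'$. By (i), applied to $M$ and to $M^{-1}$, we have $\norm{Mu} \geq 2$ and $\norm{M^{-1}u'} \geq 2$ outside an event of probability $Ce^{-ck}$. If in addition $d(H_m\xi,\xi') \leq \epsilon$, then $u'$ is within $2\epsilon$ of a unimodular multiple of $Mu/\norm{Mu}$. This gives $\norm{M^{-1}u'} \leq 1/2 + 2\Lambda^k\epsilon < 2$, a contradiction. Finally, $e^{-ck} \leq C(\epsilon^\alpha + e^{-cm})$.

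(iv) Let $k$ be maximal with $\Lambda^{10k}\epsilon \leq 1$ and put $\delta := k\Lambda^{2k}\epsilon$. Split $H_m$ into blocks of $k$ factors and a shorter last block. Replacing $\lambda$ by $\lambda' \in B(\lambda,\epsilon)$ changes the image of any point under one block by at most $\delta$.

By (i), outside an event of probability $Cme^{-ck} \leq Cm\epsilon^\alpha$, every full block $M$ satisfies $\norm{Mu} \geq 4$, where $u$ represents the point at which the unperturbed orbit enters $M$. Suppose that the perturbed orbit enters $M$ within distance $2\delta$ of this point, with representative $u'$. Then $\norm{Mu'} \geq 4 - 4\Lambda^k\delta \geq 1$. By \eqref{chordal}, the two orbits leave the block within distance $\delta/2 + \delta \leq 2\delta$. By induction this holds for all full blocks. After the last block the distance is at most $3\Lambda^{2k}\delta \leq \epsilon^{1/2}$.
\end{proof}

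By conditioning, $\xi$ and $\xi'$ may be random as long as they are independent of the factors. Next we show that the effect of cutting the matrix is determined by the entries near the cut. Put
\[I_{p,j,q} := \log\abs{P_{[p,q]}} - \log\abs{P_{[p,j]}} - \log\abs{P_{[j+1,q]}}.\]

\begin{lem} \label{local}
If the intervals $[p,j]$ and $[j+1,q]$ both have at least $\ell$ sites, then
\[\E\int_K \abs{I_{p,j,q} - I_{j-\ell+1,j,j+\ell}} \, dA \leq Ce^{-c\ell}.\]
\end{lem}

\begin{proof}
With $x = x_{[p,j]}$ and $y = y_{[j+1,q]}$, equation \eqref{glue} reads
\[I_{p,j,q} = \log d(x,y) - \log d(x,0) - \log d(y,\infty).\]
We shorten the two intervals one site at a time, always at the outer end of a longer one. Consider a step that reduces the left interval from $m+1$ to $m$ sites and replaces $x$ by $x'$. Fix $\lambda \in K$. By Lemma \ref{products}(ii) and (iii), outside an event of exponentially small probability in $m$,
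\[d(x,x') \leq e^{-cm} \quad \text{and} \quad d(x',y),\ d(x',0) \geq e^{-cm/2}.\]
In that case $I$ changes by at most $Ce^{-cm/2}$. The change always has $L^2(K)$-norm at most $Cm$, because all degrees involved are at most $2m+2$. By the Cauchy-Schwarz inequality on the product of $K$ and the probability space, its expected $L^1(K)$-norm is at most $Ce^{-cm}$, with a new $c$. A step on the right is treated in the same way, with $y$ and $\infty$ in place of $x$ and $0$. Each $m \geq \ell$ occurs at most twice, so summing proves the lemma.
\end{proof}

For a given $\ell$, define the signed measures
\[J_j := N_{[j-\ell+1,j+\ell]} - N_{[j-\ell+1,j]} - N_{[j+1,j+\ell]}.\]
Split $[1,n]$ at sites $j_1 < \ldots < j_m$ into intervals $\Lambda_1, \ldots, \Lambda_{m+1}$ of length at least $\ell$. Then \eqref{green} and Lemma \ref{local} give, for $f \in C_c^2(\C)$ supported in $K$,
\begin{equation} \label{blocks}
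\E\,\Bigl|N_n(f) - \sum_{i=1}^{m+1} N_{\Lambda_i}(f) - \sum_{i=1}^m J_{j_i}(f)\Bigr| \leq Cm\norm{\Delta f}_\infty e^{-c\ell}.
\end{equation}
This yields the properties of the density of states that we need.

\begin{cor} \label{dos}
The measures $\frac{1}{n}\E N_n$ converge weakly to a probability measure $\nu$ without atoms. For $L \geq \ell$ and $f \in C_c^2(\C)$ supported in $K$,
\begin{equation} \label{mean}
\abs{L\nu(f) - \E N_L(f) - \E J_0(f)} \leq C\norm{\Delta f}_\infty e^{-c\ell}.
\end{equation}
Moreover, $\nu(B(z,r)) \leq Cr^\alpha$ for all $z \in K$ and $r > 0$.
\end{cor}

\begin{proof}
Apply \eqref{blocks} with $m$ intervals of length $L$ and a last one of length between $L$ and $2L$. As $n \to \infty$, every limit point of $\frac{L}{n}\E N_n(f)$ is within $C\norm{\Delta f}_\infty e^{-c\ell}$ of $\E N_L(f) + \E J_0(f)$. Since $\ell = L$ may be arbitrarily large, $\frac{1}{n}\E N_n(f)$ converges. These probability measures live on a fixed disk and $\Ec$ has at most one point, so they converge weakly. This also proves \eqref{mean}.

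Let $r$ be small and enlarge $K$ slightly. Take $0 \leq f \leq 1$ equal to one on $B(z,r)$ and supported in $B(z,2r)$, with $\norm{\Delta f}_\infty \leq Cr^{-2}$. For $L = \ell$, \eqref{mean} gives $\ell\nu(f) \leq \E N_{2\ell}(f) + Cr^{-2}e^{-c\ell}$. The eigenvalues of $A_{2\ell}$ are the zeros of $x_{[1,2\ell]}$. By Lemma \ref{products}(iii) and (iv), one of them lies in $B(z,2r)$ with probability at most $C(\ell r^{\alpha/2} + e^{-c\ell})$. Choosing $\ell$ to be a large multiple of $\abs{\log r}$ gives the last assertion, with a smaller $\alpha$.

It remains to exclude an atom in $\Ec$. For $\lambda$ in a fixed disk containing $\Ec$ we have
\[\abs{P_n} = \norm{(P_n,P_{n-1})} \, d(x_{[1,n]},0) \geq C_0^{-n}d(x_{[1,n]},0),\]
where $C_0$ does not depend on $\lambda$. By Lemma \ref{products}(iii), $\frac{1}{n}\log d(x_{[1,n]},0) \to 0$ in probability for $\lambda \notin \Ec$. The functions $\frac{1}{n}\log\abs{P_n}$ are bounded in $L^2$ of the disk, and their expectations converge in $L^1$ to $\int\log\abs{\lambda - \zeta} \, d\nu(\zeta)$. Hence this potential is at least $-\log C_0$ almost everywhere in the disk. At an atom it would tend to $-\infty$.
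\end{proof}

We come to the first main result.

\begin{thm} \label{separation}
For every compact $K \subset \C \setminus \Ec$ there are $C,c,\beta > 0$ such that the following holds for all $n \geq 1$ and $r \geq 0$. With probability at least
\[1 - Cn^4r^\beta - Ce^{-cn},\]
every eigenvalue of $A_n$ in $K$ is algebraically simple and has distance greater than $r$ from all other eigenvalues.
\end{thm}

\begin{proof}
Let $K' \subset \C \setminus \Ec$ be a compact neighbourhood of $K$. Put
\[\ell := \lfloor n/3 \rfloor, \quad \rho := \max\{(nr)^{1/2},e^{-c_1n}\}, \quad \eta := \rho^{1/8},\]
where $c_1 > 0$ is a small constant. We may assume that $\rho$ is small, since otherwise the assertion is trivial for large $C$.

\medskip

\noindent \textbf{Claim 1:} Outside an event of probability $Ce^{-cn}$, every eigenvalue of $A_n$ in $K$ is within $\rho$ of an eigenvalue of $A_{[1,n-\ell]}$ or of $A_{[\ell+1,n]}$.

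\medskip

\noindent Consider
\[D := I_{1,\ell,n} - I_{1,\ell,n-\ell} = \log\abs{\frac{P_{[1,n]}P_{[\ell+1,n-\ell]}}{P_{[1,n-\ell]}P_{[\ell+1,n]}}}.\]
By Lemma \ref{local}, $\E\int_{K'}\abs{D} \, dA \leq Ce^{-c\ell}$. Suppose that some eigenvalue $\lambda_* \in K$ violates the claim. Take $f \geq 0$ supported in $B(\lambda_*,\rho)$ with $f(\lambda_*) = 1$ and $\norm{\Delta f}_\infty \leq C\rho^{-2}$. Then \eqref{green} gives $1 \leq C\rho^{-2}\int_{K'}\abs{D} \, dA$. By Markov's inequality this has probability at most $C\rho^{-2}e^{-c\ell}$, which proves the claim if $c_1$ is small enough.

\medskip

\noindent \textbf{Claim 2:} Outside an event of probability $Cn^3(\eta^\alpha + e^{-c\ell})$, the following holds for all $1 \leq j \leq n - \ell$ and all zeros $\mu \in K'$ of $P_j$. With $x := x_{[1,j]}$ and $y := y_{[j+1,n]}$,
\begin{itemize}
\item[(a)] $y(\mu)$ has chordal distance greater than $\eta$ from $0$, from $\infty$ and from every critical value of $x$,
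\item[(b)] $d(y(\lambda),y(\mu)) \leq (3\rho)^{1/2}$ for all $\lambda \in B(\mu,3\rho)$.
\end{itemize}

\noindent Condition on the entries with index at most $j$. This fixes the rational function $x$, the at most $j$ points $\mu$, and the at most $2j-2$ critical values of $x$. The function $y$ is independent of these data and is the image of $0$ under at least $\ell$ independent maps. Now apply Lemma \ref{products}(iii) and (iv), and sum over $j$, $\mu$ and the forbidden values.

\medskip

\noindent \textbf{Claim 3:} Assume the conclusion of Claim 2. Let $\lambda_* \in K$ be an eigenvalue of $A_n$ within $\rho$ of a zero of $P_j$ for some $j \leq n - \ell$. Then $\lambda_*$ is simple, and there is no other eigenvalue in $B(\lambda_*,c\rho^{5/4}/n)$.

\medskip

\noindent Take the smallest such $j$, and let $\mu$ be a zero of $P_j$ with $\abs{\lambda_* - \mu} \leq \rho$. By (a) we have $\abs{y(\mu)} \leq 1/\eta$. Hence (b) and Cauchy's estimate give
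\begin{equation} \label{slow}
\abs{y - y(\mu)} \leq C\rho^{1/2}\eta^{-2} = C\eta^2 \ \text{ on } B(\mu,3\rho), \qquad \abs{y'} \leq C\eta^2/\rho \ \text{ on } B(\mu,2\rho).
\end{equation}
Since $y$ is finite on $B(\mu,3\rho)$, the polynomial $P_{[j+1,n]}$ has no zero there. By \eqref{glue}, $P_n = P_{[j+1,n]}(P_j - yP_{j-1})$. As $P_j$ and $P_{j-1}$ have no common zero, the zeros of $P_n$ in this disk are those of $x - y$, with the same multiplicities. In particular $x(\lambda_*) = y(\lambda_*)$.

By (a) and \eqref{slow}, the disk $U := B(x(\lambda_*),\eta/2)$ contains neither $0$ nor a critical value of $x$. So $x$ has a univalent inverse branch on $U$ that sends $x(\lambda_*)$ to $\lambda_*$. It takes finite values because $x(\infty) = \infty$. By Koebe's one-quarter theorem its image contains $B(\lambda_*,s)$, where
\[X := \abs{x'(\lambda_*)}, \qquad s := \frac{\eta}{8X}.\]
The image does not contain $\mu$, because $x(\mu) = 0$. Therefore $s \leq \rho$, that is, $X \geq \eta/(8\rho)$.

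On $B(\lambda_*,s)$ we have $\abs{x - x(\lambda_*)} \leq \eta/2 = 4Xs$. By Cauchy's estimates there is an absolute constant $c_0 \in (0,1)$ such that $\abs{x' - x'(\lambda_*)} \leq X/4$ on $B(\lambda_*,c_0s)$. On the same disk, \eqref{slow} gives $\abs{y'} \leq 8C\eta X \leq X/4$. Thus $(x-y)'$ stays within $X/2$ of $x'(\lambda_*)$. It follows that $\lambda_*$ is a simple zero of $x - y$, and the only one in $B(\lambda_*,c_0s)$.

It remains to bound $X$ from above, and here we use the minimality of $j$. If $j = 1$, then $X = 1$. Otherwise
\[x = \lambda - v_j - R, \qquad R := w_jP_{j-2}/P_{j-1}.\]
All zeros and poles of $R$ are farther than $\rho$ from $\lambda_*$, so $\abs{R'/R} \leq 2n/\rho$ at $\lambda_*$. Also $\abs{R(\lambda_*)} \leq C/\eta$. Hence $X \leq Cn/(\eta\rho)$ and $c_0s \geq c\eta^2\rho/n = c\rho^{5/4}/n$. This proves Claim 3.

\medskip

The eigenvalues depend only on $v_1, \ldots, v_n$ and $w_2, \ldots, w_n$, whose joint law is invariant under reversing the order of the sites. So Claims 2 and 3 also hold for the sections $A_{[j+1,n]}$ with $j \geq \ell$. By Claim 1 this covers all eigenvalues in $K$. Since $c\rho^{5/4}/n > \rho^2/n \geq r$, the theorem follows with $\beta = \alpha/16$.
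\end{proof}

\begin{cor} \label{simple}
In the Feinberg-Zee model, all non-zero eigenvalues of $A_n$ are algebraically simple with probability at least $1 - Ce^{-cn}$.
\end{cor}

\begin{proof}
Here $P_n$ is monic with integer coefficients. A non-zero multiple root therefore has a Galois conjugate of modulus at least one, which is again a multiple root. Apply Theorem \ref{separation} with $r = 0$ and $K = \{1 \leq \abs{\lambda} \leq 2\}$.
\end{proof}

Theorem \ref{separation} bounds the total number of close pairs. We need to compare their number in a given small disk with the mass of that disk, about which we know little. The next lemma, a standard kind of covering argument, does this at almost every point. Its second part is only needed for \eqref{radial}.

\begin{lem} \label{typical}
(i) Let $(\mu_k)$ be finite measures on $\C$. For $\nu$-almost every $z$, all sufficiently large $k$ and all $2^{-k-1} < r \leq 2^{-k}$,
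\[\mu_k(B(z,2r)) \leq k^2\mu_k(\C) \, \nu(B(z,r)).\]
In particular, for $\nu$-almost every $z$ and small $r$,
\begin{equation} \label{doubling}
\nu(B(z,2r)) \leq C(\log r)^2\nu(B(z,r)) \quad \text{and} \quad r^3 \leq \nu(B(z,r)).
\end{equation}
If $\nu$ is supported in $\R$, then $B(z,r)$ may be replaced by $[z,z+r]$ or by $[z-r,z]$ on the right-hand sides.

(ii) For $\nu$-almost every $z$, the function $t \mapsto \nu(B(z,t))$ is H\"older continuous on some interval $[0,t_0]$.
\end{lem}

\begin{proof}
(i) We may assume $\mu_k(\C) = 1$. Partition the plane into squares $Q$ of side $2^{-k-2}$, and let $\hat{Q}$ be the concentric square with $20$ times that side. For $z \in Q$ we have $Q \subset B(z,r)$ and $B(z,2r) \subset \hat{Q}$. The squares with $\nu(Q) < k^{-2}\mu_k(\hat{Q})$ have total $\nu$-measure at most $Ck^{-2}$, so the Borel-Cantelli lemma applies. For \eqref{doubling}, take $\mu_k$ to be $\nu$, and then area measure on a large disk. On the line, use in addition that the points $z \in Q$ with $\nu(Q \cap [z,\infty)) < \delta$ form a set of measure at most $\delta$, and likewise for $(-\infty,z]$.

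(ii) It suffices to prove this for the restriction $\nu_K$ of $\nu$ to $K$. Let $\delta$ be small. Call $z \in K$ bad if some annulus $\{\lambda : \abs{\abs{\lambda - z} - t} \leq \delta\}$ with $t \leq 1$ has $\nu_K$-measure at least $\delta^{\alpha/8}$.

Consider two such annuli whose centres are at least $\delta^{1/4}$ apart. Subtracting the squared distances from the centres shows that, on their intersection, the coordinate along the line of centres is determined up to $C\delta^{3/4}$. So is the square of the perpendicular coordinate. The intersection is therefore covered by two disks of radius $C\delta^{3/8}$, and it has measure at most $C\delta^{3\alpha/8}$ by Corollary \ref{dos}.

If there were $m := \lceil 2\delta^{-\alpha/8} \rceil$ bad points at mutual distance at least $\delta^{1/4}$, inclusion-exclusion would give $1 \geq 2 - Cm^2\delta^{3\alpha/8}$, which is false for small $\delta$. Hence the bad points are covered by $m$ disks of radius $\delta^{1/4}$, of total measure at most $C\delta^{\alpha/8}$. Apply the Borel-Cantelli lemma along $\delta = 2^{-k}$.
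\end{proof}

Recall that a Poisson process $\Pi$ with intensity $\tau$ is characterized by $\E e^{-\Pi(f)} = \exp(-\tau(1 - e^{-f}))$ for $f \geq 0$. Convergence of these expectations for smooth, compactly supported $f$ implies convergence in distribution. The second main result compares them with those of the eigenvalues.

\begin{thm} \label{poisson}
For $\nu$-almost every $z$ there are $\kappa,r_0 > 0$ with the following property. Let $0 < r < r_0$ and $n \geq \abs{\log r}^4$. Let $f \geq 0$ be a $C^2$-function with compact support in $B(z,r)$ and $\norm{f}_{C^2} \leq e^{(\log r)^2}$. Then
\begin{equation} \label{main}
\abs{\E\exp\Bigl(-\sum_{j=1}^n f(\lambda_j)\Bigr) - \exp\Bigl(-n\int(1 - e^{-f}) \, d\nu\Bigr)} \leq r^\kappa\bigl(1 + n\nu(B(z,r))\bigr).
\end{equation}
If also $\gamma(z) > g$, the same holds for the eigenvalues of $A_n(\varphi)$, for every $\varphi \in \R$.
\end{thm}

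\begin{proof}
Since $\nu(\Ec) = 0$, it suffices to consider $z$ in the interior of a fixed $K$. Let $\alpha$ and $\beta$ be as in Corollary \ref{dos} and Theorem \ref{separation}. For $k \geq 1$ put
\[\sigma := \min\{\alpha,\beta\}/5, \qquad L := \lceil 2^{\sigma k} \rceil, \qquad \ell := k^3.\]
Let $N_L^*$ count the eigenvalues of $A_L$ in $K$ that are multiple or have another eigenvalue within distance $2^{1-k}$. By Theorem \ref{separation}, $\E N_L^*(\C) \leq CL^52^{-\beta k} + CLe^{-cL} \leq C$. Hence the measures
\[\mu_k := \E(N_L^* + N_{2\ell} + 2N_\ell), \qquad \mu_k' := \sum_{L'=1}^{2L} \E N_{L'}\]
have total mass at most $Ck^3$ and $4L^2$.

Fix a point $z$ at which Lemma \ref{typical}(i) holds for both sequences and \eqref{doubling} holds. Let $k$ be large and $2^{-k-1} < r \leq 2^{-k}$. Write $B := B(z,r)$ and $\theta := \nu(B)$. Corollary \ref{dos} gives $\theta \leq CL^{-3}$, and so
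\begin{equation} \label{small}
\mu_k(B) \leq Ck^5\theta, \qquad \mu_k'(B) \leq 4k^2L^2\theta \leq Ck^2/L.
\end{equation}
Put $F := 1 - e^{-f}$. The Laplacians of $f$ and $F$ are bounded by $Ce^{2k^2}$, while $\theta \geq r^3$. Thus, for large $k$,
\begin{equation} \label{tiny}
(\norm{\Delta f}_\infty + \norm{\Delta F}_\infty) \, e^{-c\ell} \leq \theta/L.
\end{equation}

Split $[1,n]$ into $m$ intervals $\Lambda_1, \ldots, \Lambda_m$ of length $L$ and a last interval of length between $L$ and $2L$. If $n < L$, take $m = 0$ and the single interval $[1,n]$. Outside an event of probability $m\mu_k(B) + \mu_k'(B)$, the last interval and the measures $J_{j_i}$ in \eqref{blocks} put no mass in $B$. The variables $N_{\Lambda_1}(f), \ldots, N_{\Lambda_m}(f)$ are i.i.d., and $t \mapsto e^{-t}$ is $1$-Lipschitz on $[0,\infty)$. So \eqref{blocks}, \eqref{small} and \eqref{tiny} imply
\begin{equation} \label{step1}
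\abs{\E e^{-N_n(f)} - (1-p)^m} \leq Cmk^5\theta + Ck^2/L, \qquad p := \E\bigl(1 - e^{-N_L(f)}\bigr).
\end{equation}

If $A_L$ has at most one eigenvalue in $B$, then $1 - e^{-N_L(f)} = N_L(F)$. Otherwise the two sides differ by at most $N_L(B) = N_L^*(B)$. Together with \eqref{mean}, applied to $F$, this gives
\begin{equation} \label{step2}
\abs{p - L\nu(F)} \leq \mu_k(B) + C\theta \leq Ck^5\theta.
\end{equation}
In particular $p \leq CL\theta \leq C/L$. For $p \leq 1/2$ we have $\abs{(1-p)^m - e^{-mp}} \leq p$. Also $0 \leq n - mL \leq 2L$. Thus \eqref{step1} and \eqref{step2} show that
\[\abs{\E e^{-N_n(f)} - e^{-n\nu(F)}} \leq Ck^5(1 + n\theta)/L,\]
which is \eqref{main} with $\kappa = \sigma/2$.

Now let $\gamma(z) > g$. The hypothesis on $n$ gives $n > 2\ell$. We have
\[Q := \det(\lambda - A_n(\varphi)) = P_n - w_1P_{[2,n-1]} - e^{i\varphi}\prod_{j=1}^n a_j - e^{-i\varphi}\prod_{j=1}^n b_j\]
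and, with $u = (1,0)^T$,
\[\abs{P_n} = \norm{G_n \cdots G_1u} \, d(x_{[1,n]},0) \prod_{j=1}^n \abs{w_j}^{1/2}.\]
The matrices $\abs{b_j/a_j}^{\pm 1/2}G_j$ have Lyapunov exponent at least $\gamma(z) - g > 0$ at $z$. The proof of Lemma \ref{products}(i) therefore applies to them for $\lambda$ in a disk $K_z$ around $z$. Fix $\lambda \in K_z$. Using also Lemma \ref{products}(iii), we see that outside an event of probability $Ce^{-c\ell}$ the last two terms of $Q$ have modulus at most $e^{-c\ell}\abs{P_n}$. The second term satisfies
\[w_1P_{[2,n-1]}/P_n = y_{[1,n]}/x_{[2,n]}.\]
Put $x := x_{[n-\ell+1,n]}$ and $y := y_{[1,\ell]}$, which are independent. By Lemma \ref{products}(ii) and (iii), outside a further event of exponentially small probability in $\ell$,
\[d(x_{[2,n]},x),\ d(y_{[1,n]},y) \leq e^{-c\ell} \quad \text{and} \quad d(x,y),\ d(x,0),\ d(y,\infty) \geq e^{-c\ell/10}.\]
Since $\abs{1 - y/x} \geq d(x,y)$, the difference $\log\abs{Q/P_n} - \log\abs{1 - y/x}$ is then at most $Ce^{-c\ell/2}$ in modulus. Its $L^2(K_z)$-norm is always at most $Cn$. As in Lemma \ref{local}, the eigenvalue counting measure $\tilde{N}_n$ of $A_n(\varphi)$ therefore satisfies
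\[\E\,\bigl|\tilde{N}_n(f) - N_n(f) - J(f)\bigr| \leq Cn\norm{\Delta f}_\infty e^{-c\ell} \leq Cn\theta/L.\]
Here $J = \frac{1}{2\pi}\Delta\log\abs{1 - y/x}$ has the same law as $J_0$, by \eqref{glue}. It puts mass in $B$ with probability at most $\mu_k(B) \leq Ck^5/L$. So \eqref{main} carries over to $\tilde{N}_n$.
\end{proof}

The limit laws stated in the introduction now follow.

\begin{cor} \label{limits}
For $\nu$-almost every $z$, the following hold in distribution as $n \to \infty$.
\begin{itemize}
\item[(i)] Suppose that $r_n \to 0$ and that the measures $n\nu(z + r_n\,\cdot\,)$ converge vaguely to a Radon measure $\tau \neq 0$. Then $\sum_j \delta_{(\lambda_j - z)/r_n}$ converges to the Poisson process with intensity $\tau$.
\item[(ii)] The convergence \eqref{radial} holds.
\item[(iii)] If $A_n$ is self-adjoint, then the convergence \eqref{line} holds.
\end{itemize}
If $\gamma(z) > g$, the same is true for $A_n(\varphi)$.
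\end{cor}

\begin{proof}
(i) Corollary \ref{dos} and $\tau \neq 0$ imply $n \geq cr_n^{-\alpha}$. Apply \eqref{main} to $f(\lambda) = \psi((\lambda - z)/r_n)$ with $0 \leq \psi \in C_c^2(\C)$.

(ii) Let $\psi \geq 0$ be a Lipschitz function on $[0,\infty)$ supported in $[0,s]$. Put $M(t) := \nu(B(z,t))$ and $f_n(\lambda) := \psi(nM(\abs{\lambda - z}))$. By Lemma \ref{typical}, $M$ is H\"older continuous near zero and positive for $t > 0$. Hence, for large $n$,
\[n\nu(1 - e^{-f_n}) = \int(1 - e^{-\psi(t)}) \, dt.\]
Let $t_n$ be the least $t$ with $M(t) = s/n$. Then $f_n$ vanishes outside $B(z,t_n)$, and Corollary \ref{dos} and \eqref{doubling} give
\begin{equation} \label{scales}
cn^{-1/\alpha} \leq t_n \leq Cn^{-1/3}, \qquad n\nu(B(z,2t_n)) \leq C(\log n)^2.
\end{equation}
The H\"older norm of $f_n$ is at most a power of $n$. Mollifying at scale $n^{-T}$, with $T$ large and fixed, gives $\tilde{f}_n \geq 0$ with compact support in $B(z,2t_n)$ such that $n\|\tilde{f}_n - f_n\|_\infty \to 0$ and $\|\tilde{f}_n\|_{C^2} \leq n^C$. By \eqref{scales}, Theorem \ref{poisson} applies to $\tilde{f}_n$ with $r = 2t_n$, and the error tends to zero. Therefore
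\[\E e^{-N_n(f_n)} \to \exp\Bigl(-\int(1 - e^{-\psi(t)}) \, dt\Bigr).\]

(iii) Let $\psi \geq 0$ be Lipschitz and supported in $[-s,s]$. Let $t_n$ be the least $t$ for which both $[z-t,z]$ and $[z,z+t]$ have measure at least $s/n$. One of them has measure exactly $s/n$, so the one-sided form of \eqref{doubling} gives \eqref{scales}. By Corollary \ref{dos}, $\Nc$ is H\"older continuous near $z$. Now repeat the argument for (ii) with
\[f_n(\lambda) := \psi\bigl(n(\Nc(\operatorname{Re}\lambda) - \Nc(z))\bigr)\max\{1 - \abs{\operatorname{Im}\lambda}/t_n,0\}. \qedhere\]
\end{proof}

If the absolutely continuous part of $\nu$ has density $\varrho$, then at almost every $z$ with $\varrho(z) > 0$, Lebesgue's differentiation theorem lets us take $r_n = n^{-1/2}$ and $\tau = \varrho(z) \, dA$ in (i). This is the planar limit mentioned in the introduction. In the self-adjoint case we also obtain a law for all gaps at once.

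\begin{cor} \label{gaps}
Let $A_n$ be self-adjoint with eigenvalues $\lambda_1 \leq \ldots \leq \lambda_n$. For every $s > 0$,
\[\frac{1}{n}\#\bigl\{j < n : n(\Nc(\lambda_{j+1}) - \Nc(\lambda_j)) > s\bigr\} \to e^{-s} \quad \text{in probability}.\]
\end{cor}

\begin{proof}
For $T > 1$, let $TY_n(t)$ be the number of those indices $j$ counted above for which $\Nc(\lambda_j) \in [t,t+T/n]$. Then $Y_n \leq 1 + 1/s$, and the quantity in the corollary equals $\int_0^1 Y_n(t) \, dt + O(T/n)$. Since $\Nc$ maps $\nu$ to Lebesgue measure on $[0,1]$, Corollary \ref{limits}(iii) shows that $Y_n(t)$ converges in distribution for almost every $t \in (0,1)$. The limit $Y^T$ is $1/T$ times the number of Poisson points in $[0,T]$ that are followed by a gap longer than $s$. By dominated convergence,
\[\limsup_{n \to \infty} \E\,\Bigl|\int_0^1 Y_n(t) \, dt - e^{-s}\Bigr| \leq \E\abs{Y^T - e^{-s}}.\]
The right-hand side tends to zero as $T \to \infty$ by the law of large numbers.
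\end{proof}

\begin{rem}
In general, \eqref{radial} does not hold at every point. In the Feinberg-Zee model the non-zero eigenvalues come in pairs $\pm\lambda$, so it fails at $z = 0$. We have not determined where $\nu$ is absolutely continuous, and none of the results depend on this. They show that at $\nu$-almost every point, the local patterns formed by the eigenvalues of a random finite or periodic Feinberg-Zee matrix are asymptotically those of independent samples from $\nu$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AmHaNe} A. Amir, N. Hatano and D.R. Nelson: \emph{Non-Hermitian Localization in Biological Networks}, Phys. Rev. E 93 (2016), 042310.
\bibitem{BeQu} Y. Benoist and J.-F. Quint: \emph{Random Walks on Reductive Groups}, Springer, Cham, 2016.
\bibitem{BoLa} P. Bougerol and J. Lacroix: \emph{Products of Random Matrices with Applications to Schr\"odinger Operators}, Birkh\"auser, Boston, 1985.
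\bibitem{Bo} J. Bourgain: \emph{On Eigenvalue Spacings for the 1-D Anderson Model with Singular Site Distribution}, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014, 71-83.
\bibitem{CaKlMa} R. Carmona, A. Klein and F. Martinelli: \emph{Anderson Localization for Bernoulli and Other Singular Potentials}, Comm. Math. Phys. 108 (1987), 41-66.
\bibitem{ChaChoLi2} S.N. Chandler-Wilde, R. Chonchaiya and M. Lindner: \emph{On the Spectra and Pseudospectra of a Class of Non-Self-Adjoint Random Matrices and Operators}, Operators and Matrices 7 (2013), 739-775.
\bibitem{ChaDa} S.N. Chandler-Wilde and E.B. Davies: \emph{Spectrum of a Feinberg-Zee Random Hopping Matrix}, J. Spectr. Theory 2 (2012), 147-179.
\bibitem{ChaHa} S.N. Chandler-Wilde and R. Hagger: \emph{On Symmetries of the Feinberg-Zee Random Hopping Matrix}, arXiv:1509.00791.
\bibitem{FeZee} J. Feinberg and A. Zee: \emph{Non-Hermitian Localization and Delocalization}, Phys. Rev. E 59 (1999), 6433-6443.
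\bibitem{Fu} H. Furstenberg: \emph{Noncommuting Random Products}, Trans. Amer. Math. Soc. 108 (1963), 377-428.
\bibitem{GeKl} F. Germinet and F. Klopp: \emph{Spectral Statistics for Random Schr\"odinger Operators in the Localized Regime}, J. Eur. Math. Soc. 16 (2014), 1967-2031.
\bibitem{GoKh2} I.Ya. Goldsheid and B.A. Khoruzhenko: \emph{Regular Spacings of Complex Eigenvalues in the One-Dimensional Non-Hermitian Anderson Model}, Comm. Math. Phys. 238 (2003), 505-524.
\bibitem{GoKh} I.Ya. Goldsheid and B.A. Khoruzhenko: \emph{The Thouless Formula for Random Non-Hermitian Jacobi Matrices}, Israel J. Math. 148 (2005), 331-346.
\bibitem{GoSch} M. Goldstein and W. Schlag: \emph{Fine Properties of the Integrated Density of States and a Quantitative Separation Property of the Dirichlet Eigenvalues}, Geom. Funct. Anal. 18 (2008), 755-869.
\bibitem{Ha} R. Hagger: \emph{Symmetries of the Feinberg-Zee Random Hopping Matrix}, Random Matrices Theory Appl. 4 (2015), 1550016.
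\bibitem{Ha2} R. Hagger: \emph{The Eigenvalues of Tridiagonal Sign Matrices are Dense in the Spectra of Periodic Tridiagonal Sign Operators}, arXiv:1412.1724.
\bibitem{HiNa} P.D. Hislop and F. Nakano: \emph{Eigenvalue Statistics for Random Polymer Models: Localization and Delocalization}, Preprint.
\bibitem{HoOrZee} D.E. Holz, H. Orland and A. Zee: \emph{On the Remarkable Spectrum of a Non-Hermitian Random Matrix Model}, J. Phys. A 36 (2003), 3385-3400.
\bibitem{Kl} F. Klopp: \emph{Inverse Tunneling Estimates and Applications to the Study of Spectral Statistics of Random Operators on the Real Line}, J. Reine Angew. Math. 690 (2014), 79-113.
\bibitem{Mi} N. Minami: \emph{Local Fluctuation of the Spectrum of a Multidimensional Anderson Tight Binding Model}, Comm. Math. Phys. 177 (1996), 709-725.
\bibitem{Mo} S.A. Molchanov: \emph{The Local Structure of the Spectrum of the One-Dimensional Schr\"odinger Operator}, Comm. Math. Phys. 78 (1981), 429-446.
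\end{thebibliography}

\end{document}
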